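\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pf}{\mathbb{P}_f}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\title{Sharp Adaptive Rates for Smooth and Nonsmooth\\ Integral Functionals of a Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax and adaptive rates, including logarithmic factors, for estimating $\int T(f)d\mu$ when $f$ is a $\beta$-H\"older density on $[0,1]^d$ and $T$ has H\"older smoothness $s$. The results cover all $\beta,s>0$ and $d\ge1$. The adaptive estimator requires no knowledge of the H\"older ball and no lower bound on $f$. The minimax rate is the sum of the parametric rate, the rate for quadratic functionals and a third term governed by $s$, and only the second term pays for adaptation. For the entropy we obtain, adaptively and for all $\beta>0$, the exact rate $n^{-1/2}+n^{-\beta/(\beta+d)}(\log n)^{-(\beta+2d)/(\beta+d)}$. This removes the restriction $\beta\le2$ of earlier work and disproves a conjecture of Jiao, Gao and Han. The main tool is a multiscale estimator of polynomials of degree of order $\log n$.
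\end{abstract}

\section*{Introduction}

Entropies, norms and distances to a reference distribution are all integrals of a nonlinear function of a density, and their estimation has a long history. Let $X_1,\dots,X_n$ be i.i.d.\ with a density $f$ in a H\"older ball $H(\beta,L)$ on $\Omega=[0,1]^d$. The object of interest is $\phi(f)=\int T(f)d\mu$, where $\mu$ is Lebesgue measure. For sufficiently smooth nonlinear $T$, the minimax mean squared error is of order $n^{-1}+n^{-8\beta/(4\beta+d)}$; see \citet{BR}, \citet{BM}, \citet{La}, \citet{KP} and \citet{TLRV}. The estimators in these papers use the value of $\beta$ when $\beta<d/4$.

Adaptation to $\beta$ is well understood for quadratic functionals, where it costs a power of $\log n$ in the range $\beta<d/4$ \citep{ELa,ELb,GN}. \citet{LMRT} treat other functionals that can be estimated by second order U-statistics, and \citet{CGL} study the $L_2$ norm. Our starting point is the work of \citet{MTR} on functionals of higher order. For $d=1$, $\beta<1/4$ and densities lying between known positive constants, their adaptive estimator of $\int f^3d\mu$ has mean squared error
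\[
O\Big(n^{-\frac{8\beta}{1+4\beta}}(\log n)^{\frac{4(\beta+\varepsilon)}{1+4(\beta+\varepsilon)}}\Big)\qquad\text{for every }\varepsilon>0 .
\]
They outline an extension to integrands with a fourth order expansion, and a lower bound with $\varepsilon=0$.

Nonsmooth integrands have been studied by polynomial approximation \citep{LNS,CL,JVHW,WY,GL}. Over H\"older balls this method has left logarithmic gaps. For the $L_1$ norm in white noise, \citet{HJM} show that the rate $(n\log n)^{-\beta/(2\beta+1)}$ of \citet{LNS} is sharp over Besov balls of finite integrability index, and they expect the same over H\"older balls. For the entropy of a density that may vanish, \citet{HJWW} obtain the rate $n^{-1/2}+(n\log n)^{-\beta/(\beta+d)}$ for $\beta\le2$ over balls defined by $L_p$ smoothness, $2\le p<\infty$. They leave $\beta>2$ open, and their lower bound for H\"older balls is smaller by a power of $\log n$. \citet{JGH} give an estimator that adapts to $\beta\le2$ up to logarithmic factors. They conjecture that the rate of \citet{HJWW} is also the minimax rate over H\"older balls.

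This paper makes two contributions. To state them, put
\[
r_n(\beta,t)=\Big(\frac{\sqrt t}{n}\Big)^{\frac{4\beta}{4\beta+d}},\qquad
\epsilon_n(\beta)=n^{-\frac{\beta}{2\beta+d}}(\log n)^{-\frac{\beta+d}{2\beta+d}},\qquad
\eta_n(\beta)=n^{-\frac{\beta}{\beta+d}}(\log n)^{-\frac{\beta+2d}{\beta+d}} .
\]
First, for every $s>0$ and every $T$ of smoothness $s$, one estimator has mean squared error
\[
O\big(n^{-1}+r_n^2(\beta,\log n)+\epsilon_n^{2s}(\beta)\big)
\]
over all balls $H(\beta,L)$. For known $\beta$ the middle term becomes $r_n^2(\beta,1)$, and we prove matching lower bounds. For smooth $T$ this removes the $\varepsilon$ of \citet{MTR}, along with their restrictions on $d$, $\beta$ and $f$. It also identifies exactly how smooth $T$ must be for the classical rate to hold. Second, the minimax rate for the entropy is $n^{-1/2}+\eta_n(\beta)$ for all $\beta>0$, and it is attained adaptively. Since $\eta_n(\beta)=(n\log n)^{-\beta/(\beta+d)}(\log n)^{-2d/(\beta+d)}$, the conjecture of \citet{JGH} fails for every $\beta<d$.

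Section 1 explains the ideas and Section 2 sets up notation. Sections 3 and 4 give two general results, on Lepski's method and on polynomials of high degree. We apply them to $\int T(f)d\mu$ in Section 5 and to the entropy in Section 6. Section 7 gives the lower bounds, and Section 8 discusses what remains open. Proofs are in the Appendix.

\section{Heuristics of the Main Idea}

This section is informal, and no proof relies on it. The method of \citet{Le} needs, for each trial smoothness $b$, an estimator that is accurate with high probability whenever $f$ is at least $b$-smooth. We begin with a pilot estimator $g$, built on $K$ cubes, whose error $h=f-g$ has size $\delta$. We then estimate $\int T(g+h)d\mu$ by U-statistics.

Under Poisson sampling the statistics attached to different cubes are independent. Truncating each of them, as in robust mean estimation \citep{Ca}, turns a variance bound $V$ into a deviation bound $\sqrt{Vt}$ with failure probability $2e^{-t}$. With $t\asymp\log n$ this gives exactly the price of adaptation. Only second moments of U-statistics are needed, whatever their order.

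On a window of width $\delta$, a polynomial of degree $m\asymp\log n$ approximates $T$ to within $(\delta/m)^s$. It remains to estimate the powers $h(x)^l$ for $l\le m$. Earlier constructions smooth $f$ at a single resolution, which must be fine enough to make the smoothing error as small as the approximation error. Instead we write $h=\sum_{j\ge0}\Delta_j$, where $\Delta_j$ lives $j$ dyadic levels below the pilot. In the expansion of $h^l$ we keep the products $\Delta_{j_1}\cdots\Delta_{j_l}$ with $j_1+\dots+j_l\le Am$. The H\"older condition makes the discarded part exponentially small in $m$. The retained part inflates the variance by only $e^{O(m)}$, which averaging over the $K$ cubes absorbs. Truncations of this type were used for U-statistics of fixed order by \citet{RLTV} and \citet{TLRV}.

For the entropy the noise must be small where $f$ is small. Nonnegative kernels ensure this, but they cannot exploit smoothness above $2$. We use instead projections weighted by an upper confidence bound for $f$. Their variance may be large at some points, but a trace identity controls its average over each cube, and that suffices.

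\section{Notation}

\begin{defn}
For $\beta>0$, let $q$ be the largest integer below $\beta$. The norm $\|f\|_{C^\beta}$ is the maximum of the supremum norms of the partial derivatives of order at most $q$ and the $(\beta-q)$-H\"older seminorms of those of order $q$. The ball $H(\beta,L)$ consists of the densities on $\Omega$ with $\|f\|_{C^\beta}\le L$. We write $T\in C^s$ if $T:[0,\infty)\to\mathbb R$ has finite $C^s$ norm on every bounded interval.
\end{defn}

Thus $C^1$ means locally Lipschitz. We write $R(\tilde\phi,f)=\E_f(\tilde\phi-\phi(f))^2$ and $\Gamma_n[u]=n^{-1}\sum_iu(X_i)-\int uf\,d\mu$. The error of best uniform approximation of $F$ on an interval $I$ by polynomials of degree at most $m$ is $\cE_m(F;I)$, with $I=[-1,1]$ if omitted. All statements are for sufficiently large $n$. Constants implied by $\lesssim$ and $\asymp$ do not depend on $n$ or on $f$ in the class considered.

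\subsection{Piecewise polynomials}

Let $\cD_j$ be the partition of $\Omega$ into dyadic cubes of side $2^{-j}$. Given a trial smoothness $b>0$, a \emph{polynomial on a cube} has total degree at most $\lceil b\rceil$. Let $\Pi_j$ be the orthogonal projection onto the functions that are polynomials on each cube of $\cD_j$. Its kernel satisfies $|\Pi_j(x,y)|\le C2^{jd}$ and vanishes unless $x$ and $y$ lie in the same cube. In particular the $\Pi_j$ are uniformly bounded on $L_\infty$.

Let $\cF_n(b,M)$ be the class of densities $f\le M$ with the following property: whenever $2^j\ge n^{1/(3b+2d)}$, on each cube of $\cD_j$ there is a polynomial $p$ with $|f-p|\le2^{-jb}$.

\begin{lemma}\label{lem:class}
There is $A_0=A_0(\beta,L,d)$ such that every $f\in H(\beta,L)$ belongs to $\cF_n(b,M)$ for all $M\ge\|f\|_\infty$ and $0<b\le\beta-A_0/\log n$.
\end{lemma}

In the constructions below, constants may depend on $d,T,s,M$ and $b$, but not on $t$. They can be chosen uniformly over $b\in[1/a,a]$ for each integer $a$, and we make this choice with $a=a(b):=\lceil\max(b,1/b)\rceil$.

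\subsection{Sample splitting and U-statistics}

Split the sample into halves of sizes $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. From each half retain an independent Poisson number of observations with mean $\nu=n/4$. This produces independent Poisson processes $\cN_1,\cN_2$ of intensity $\nu f$, unless a half is too short. That event has probability at most $2e^{-cn}$, and on it we set our candidate estimators to zero. In the analysis we extend both halves by further observations and count this event as exceptional.

The pilot $g$ is computed from the first half, and $h=f-g$. We write $\mathbb A u$ for the average of $u$ over the second half, and $\Gamma^{(2)}[u]=\mathbb Au-\int uf\,d\mu$. A statistic $\tilde\phi_{12}$ constructed in this way is \emph{cross-fitted} by forming $(n_2\tilde\phi_{12}+n_1\tilde\phi_{21})/n$, where $\tilde\phi_{21}$ exchanges the halves.

For a bounded function $u$ on $\Omega^l$ define
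\[
U(u)=\sum_{S\subset\{1,\dots,l\}}\frac{(-1)^{l-|S|}}{\nu^{|S|}}\sum_{(y_i)_{i\in S}}\ \int u(y_1,\dots,y_l)\prod_{i\notin S}g(y_i)\,dy_i ,
\]
where the inner sum is over ordered tuples of distinct points of $\cN_2$. Put $u_S=\int u\prod_{i\notin S}h(y_i)dy_i$, a function of $(y_i)_{i\in S}$. In the next lemma and in Section 4, expectations are conditional on the first half, and $\|Z\|_2=(\E Z^2)^{1/2}$.

\begin{lemma}\label{lem:U}
We have $\E U(u)=\int u\,h^{\otimes l}$ and
$\|U(u)\|_2\le\sum_S\big(|S|!\,\nu^{-|S|}\int u_S^2\,f^{\otimes S}\big)^{1/2}$.
\end{lemma}

\section{A General Result on Lepski's Method}

The following lemma supplies all the tail bounds that we need for U-statistics.

\begin{lemma}\label{lem:clip}
Let $Z_1,\dots,Z_K$ be independent with $\sum_i\E Z_i^2\le V$, and let $t\ge1$. Let $\bar Z_i$ be the point of $[-\sqrt{V/t},\sqrt{V/t}]$ nearest to $Z_i$, and put $W=\sum_i(\bar Z_i-\E Z_i)$. Then $\mathbb P(|W|>4\sqrt{Vt})\le2e^{-t}$ and $\E W^2\le2Vt$.
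\end{lemma}

Let $\theta_n$ be a target that may depend on both $f$ and the sample. Allowing a random target lets us remove the linear term common to all our estimators before comparing them.

\begin{defn}
Statistics $\hat\phi_{b,t}$, which may depend on an integer $M$, are \emph{candidates for $\theta_n$ with rate $\rho_n(b,t)$} if there are constants $C_*=C_*(a(b),M)$ and $n_0(a(b),M)$ such that
\begin{equation}\label{eq:cand}
\Pf\big(|\hat\phi_{b,t}-\theta_n|>C_*\rho_n(b,t)\big)\le5e^{-t},\qquad
\E_f\min\{(\hat\phi_{b,t}-\theta_n)^2,n\}\le C_*^2\rho_n^2(b,t)
\end{equation}
for all $b>0$, $n\ge n_0(a(b),M)$, $1\le t\le3\log n$ and $f\in\cF_n(b,M)$.
\end{defn}

We select among candidates by intersecting intervals, as in \citet{GNe}. Given $M$, consider the grid of positive multiples $b\le\log n$ of $1/\log n$ for which $n\ge n_0(a(b),M)$. Choose levels $t_b\in[1,3\log n]$; the default is $t_b=3\log n$. Let $I_b$ be the closed interval with centre $\hat\phi_{b,t_b}$ and radius $\varrho_b=C_*\rho_n(b,t_b)$. Starting from $[-n^{1/4},n^{1/4}]$, intersect with the $I_b$ in increasing order of $b$, and stop if the next intersection would be empty. Let $\hat\phi_M$ be the midpoint of the final interval.

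Finally let $\hat M=1+\lceil\|\hat f\|_\infty\rceil$, where $\hat f$ is a dyadic histogram whose number of cells is of order $\sqrt n$. Our estimator $\hat\phi$ is $\hat\phi_{\hat M}$, averaged over the auxiliary Poisson numbers.

\begin{theorem}\label{thm:lepski}
Suppose that $\hat\phi_{b,t}$ are candidates for $\theta_n$ with rate $\rho_n$, and that $|\theta_n|\le n^{1/4}$ for all $f\in H(\beta,L)$. With the default levels,
\[
\sup_{f\in H(\beta,L)}\E_f(\hat\phi-\theta_n)^2\lesssim n^{-2}+\sup_{|b-\beta|\le(A_0+1)/\log n}\rho_n^2(b,3\log n).
\]
\end{theorem}

\section{Estimation of Polynomials of Logarithmic Degree}

Fix $x\in\Omega$ and $\sigma>0$. Let $P_0,P_1,\dots$ be integral operators with bounded kernels such that, for all $j\ge0$,
\begin{equation}\label{eq:P}
|h(x)|\le\sigma,\qquad |P_jh(x)-h(x)|\le\sigma2^{-jb/2},\qquad
\frac1\nu\int P_j(x,y)^2f(y)dy\le\frac{\sigma^22^{j(b+d)}}{\log n}.
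\end{equation}
Put $u_0=P_0(x,\cdot)$ and $u_j=P_j(x,\cdot)-P_{j-1}(x,\cdot)$ for $j\ge1$. For $Q(v)=\sum_{l=0}^ma_l(v/\sigma)^l$ and a positive integer $A_1$ define
\begin{equation}\label{eq:Qhat}
\hat Q=a_0+\sum_{l=1}^m\frac{a_l}{\sigma^l}\sum_{j_1+\dots+j_l\le A_1m}U(u_{j_1}\otimes\dots\otimes u_{j_l}).
\end{equation}

\begin{theorem}\label{thm:poly}
There are constants $A_1,A_2$, depending only on $a(b)$ and $d$, with the following property. If \eqref{eq:P} holds, $1\le m\le\log n$ and $|Q|\le B$ on $[0,\sigma]$, then
\[
|\E\hat Q-Q(h(x))|\le Be^{-m},\qquad\|\hat Q\|_2\le Be^{A_2m}.
\]
\end{theorem}

Both applications use a partition into $K\ge n^{d/(3b+2d)}$ cubes. We take $m=\lfloor c_0\log n\rfloor$ with $c_0=\min\{1,d/(4A_2(3b+2d))\}$, so that
\begin{equation}\label{eq:m}
m\asymp\log n,\qquad e^{A_2m}\le K^{1/4}.
\end{equation}

\section{Minimax Adaptive Estimation of $\int T(f)d\mu$}

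Let $T\in C^s$. Since $\epsilon_n^4(b)\le r_n(b,1)$, we may replace $s$ by $\min(s,4)$ in the construction. Extend $T$ from $[0,M]$ to a function with finite $C^s(\mathbb R)$ norm. Let $J$ be the largest integer with $2^{J(2b+d)}\le n/\log n$, and put
\[
K=2^{Jd},\qquad\delta=2^{-Jb},\qquad g(x)=\frac1{n_1}\sum_{i\le n_1}\Pi_J(x,X_i),\qquad\sigma=C_1\delta,
\]
where $C_1$ is a large constant. Consider the Taylor remainder
\[
R_x(v)=T(g(x)+v)-\sum_{0\le l<s}\frac{T^{(l)}(g(x))}{l!}v^l .
\]
Let $Q_x$ be its best approximation of degree at most $m$ on $[-\sigma,\sigma]$. Define $\hat Q_x$ by \eqref{eq:Qhat} with $P_j=\Pi_{J+j}$. Best approximations depend continuously on the function approximated, so $\hat Q_x$ is measurable in $x$.

The Taylor terms of order $2\le l<s$ are estimated separately; for $l=2$ we follow \citet{La}. Let $k_2$ be the least power of $2^d$ that is at least $(n^2/t)^{d/(4b+d)}$. Let $k_3$ be the least power of $2^d$ that is at least $\max(K,k_2/\sqrt K)$. Write $\Pi^{(l)}$ for the projection $\Pi_j$ with $2^{jd}=k_l$. For $D\in\cD_J$ put $\alpha=1_D\,T^{(l)}(g)/l!$ and
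\[
u^{D,l}(y_1,\dots,y_l)=l\,\alpha(y_1)\prod_{i=2}^l\Pi^{(l)}(y_1,y_i)-(l-1)\int\alpha(x)\prod_{i=1}^l\Pi^{(l)}(x,y_i)\,dx .
\]
Set
\[
Z_D=\int_D\hat Q_x\,dx+\sum_{2\le l<s}U(u^{D,l}),\qquad V=C_2\big(\delta^{2s}K^{-1/2}+k_2/n^2\big),
\]
with $C_2$ large, and truncate $Z_D$ as in Lemma \ref{lem:clip}. The candidate $\hat\phi_{b,t}$ is the cross-fitted version of
\[
\tilde\phi_{12}=\int T(g)d\mu+\Big\{\mathbb A\,T'(g)-\int T'(g)g\,d\mu\Big\}+\sum_{D\in\cD_J}\bar Z_D .
\]
For $s\le1$ the term in braces is omitted, and $\Gamma_n[T'(f)]$ is read as zero. Let $\hat\phi$ be the estimator of Section 3. It depends only on the sample and on $T,s,d$.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $s>0$ and $T\in C^s$. The following hold for all $\beta>0$ and $L\ge1$.
\begin{enumerate}
\item[(i)] With the default levels,
\begin{equation}\label{eq:main}
\sup_{f\in H(\beta,L)}\E_f\big(\hat\phi-\phi(f)-\Gamma_n[T'(f)]\big)^2\lesssim r_n^2(\beta,\log n)+\epsilon_n^{2s}(\beta).
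\end{equation}
In particular $\sup_{f\in H(\beta,L)}R(\hat\phi,f)\lesssim n^{-1}+r_n^2(\beta,\log n)+\epsilon_n^{2s}(\beta)$.
\item[(ii)] Let $s\ge3$ and $1\le\ell_n\le\log n$, and use the levels
$t_b=\min\{3\log n,\ \ell_n+(16/d)|b-d/4|\log n\}$.
Then \eqref{eq:main} holds with $e^{-\ell_n/2}/n$ added on the right. At $\beta=d/4$ the term $r_n^2(\beta,\log n)$ may moreover be replaced by $\sqrt{\ell_n}/n$.
\item[(iii)] There is an estimator $\tilde\phi$, depending on $\beta$ and $L$, with
$\sup_{f\in H(\beta,L)}R(\tilde\phi,f)\lesssim n^{-1}+r_n^2(\beta,1)+\epsilon_n^{2s}(\beta)$.
\end{enumerate}
\end{theorem}

The term $\epsilon_n^s(\beta)$ is negligible compared with $n^{-1/2}+r_n(\beta,1)$ exactly when
\begin{equation}\label{eq:sstar}
s\ge s^*(\beta):=\begin{cases}4(2\beta+d)/(4\beta+d),&\beta\le d/4,\\ 1+d/(2\beta),&\beta\ge d/4.\end{cases}
\end{equation}
This always holds for $s\ge4$. If $\beta>d/4$ and $s\ge s^*(\beta)$, the right side of \eqref{eq:main} is $o(1/n)$. Then $\hat\phi$ is asymptotically linear with the efficient influence function $T'(f)-\int T'(f)f\,d\mu$. The second branch of \eqref{eq:sstar} agrees with the threshold for smooth functionals of a Gaussian mean in dimension $n^{d/(2\beta+d)}$ \citep{Ne,KZ}.

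Part (ii) concerns the boundary $\beta=d/4$. Taking $\ell_n=1$ gives the risk $O(1/n)$ there. Letting $\ell_n\to\infty$ arbitrarily slowly preserves efficiency for $\beta>d/4$. Section 7 shows that in general one cannot have both.

\section{Minimax Adaptive Estimation of $\int f\log f\,d\mu$}

Now let $T(u)=u\log u$. Let $J$ be the largest integer with $2^{J(b+d)}\le n/\log n$, and again put $K=2^{Jd}$ and $\delta=2^{-Jb}$.

For $D\in\cD_J$, let $\mathcal P_D$ be the finite set of polynomials $p$ with $\delta\le p\le M+5$ on $D$ whose coefficients lie in $n^{-1}\mathbb Z$ after $D$ is rescaled to $\Omega$. On $D$, the pilot $g$ maximizes the log-likelihood
\[
\mathcal L(p)=\sum_{Y\in\cN_1\cap D}\log p(Y)-\nu\int_Dp\,d\mu,\qquad p\in\mathcal P_D .
\]
With a large constant $C_0$, form the confidence set
\[
\mathcal C_D=\Big\{p\in\mathcal P_D:\int_D(\sqrt p-\sqrt g)^2d\mu\le C_0\delta/K\Big\}.
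\]
Choose $p_1,\dots,p_r\in\mathcal C_D$ so that the $p_i-g$ form a basis of the span of $\mathcal C_D-g$ with the largest absolute determinant. This is Auerbach's construction, and $r$ is at most the dimension $d_b$ of the space of polynomials. On $D$ put
\[
\tau_0=\delta+\sum_{i=1}^r(\sqrt{p_i}-\sqrt g)^2,\qquad w=g+\tau_0 .
\]

For $D'\in\cD_{J+j}$, let $q_1,\dots,q_{d_b}$ be an orthonormal basis of the polynomials in $L_2(D',d\mu/w)$. For $x,y\in D'$ define
\[
P_j(x,y)=\sum_i\frac{q_i(x)q_i(y)}{w(y)},\qquad\Lambda_j(x)=\mu(D')\sum_i\frac{q_i(x)^2}{w(x)},
\]
and let $P_j(x,y)=0$ when $x$ and $y$ lie in different cubes. With $C_1\ge1$ large, set
\[
\tau=\tau_0+\delta\sum_{j\ge0}2^{-jb}\Lambda_j,\qquad\sigma(x)=C_1\sqrt{w(x)\tau(x)} .
\]

Let $Q_x$ be the best approximation of degree at most $m$ to
\[
R_x(v)=(g(x)+v)\log\big(1+v/g(x)\big)-v\qquad\text{on}\quad I(x)=[-\min\{g(x),\sigma(x)\},\ \sigma(x)] .
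\]
Define $\hat Q_x$ by \eqref{eq:Qhat}. Put $Z_D=\int_D\hat Q_x\,dx$ and $V=C_2\delta^2K^{-1/2}\log^2n$, and truncate as in Lemma \ref{lem:clip}. The candidate $\hat\phi_{b,t}$ is the cross-fitted version of
\[
\tilde\phi_{12}=\mathbb A\log g+1-\int g\,d\mu+\sum_{D\in\cD_J}\bar Z_D .
\]

\begin{theorem}\label{thm:entropy}
Let $\phi(f)=\int f\log f\,d\mu$, and let $\hat\phi$ be the estimator of Section 3 with the default levels. For all $d\ge1$, $\beta>0$ and $L\ge1$,
\[
\sup_{f\in H(\beta,L)}\E_f\big(\hat\phi-\phi(f)-\Gamma_n[\log f]\big)^2\lesssim\eta_n^2(\beta).
\]
In particular $\sup_{f\in H(\beta,L)}R(\hat\phi,f)\lesssim n^{-1}+\eta_n^2(\beta)$.
\end{theorem}

For $\beta\ge d$ we have $\eta_n^2(\beta)=o(1/n)$, so $\hat\phi$ is asymptotically linear with the efficient influence function. No boundary condition is imposed on $f$. The theorem therefore covers the periodic H\"older balls of \citet{JGH}.

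\section{Lower Bounds}

For $0<s<4$ with $s\ne2$ let $T_s(u)=|u-1|^s$, and let $T_2(u)=(u-1)_+^2$. Then $T_s\in C^s$. Part (i) below adapts the arguments of \citet{In} and \citet{ELa}, as does the sketch in \citet{MTR}. Part (ii) uses the moment matching method of \citet{LNS} and \citet{CL}. Part (iii) is due to \citet{HJWW}; we include a proof because it follows from the same lemma as (ii).

\begin{theorem}\label{thm:lower}
Let $d\ge1$ and $\beta>0$. Suprema are over $f\in H(\beta,L)$.
\begin{enumerate}
\item[(i)] Let $T$ be continuous, and twice continuously differentiable near some $u_0>0$ with $T''(u_0)\ne0$. Let $f_0$ be an infinitely differentiable density equal to $u_0$ on a cube, and let $L>\|f_0\|_{C^\beta}$. There is $c>0$ such that, for every estimator $\tilde\phi$ and all $1\le t\le\log n$,
\[
e^tR(\tilde\phi,f_0)+\sup R(\tilde\phi,f)\ge c\,r_n^2(\beta,t),\qquad\sup R(\tilde\phi,f)\ge c/n .
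\]
\item[(ii)] If $T=T_s$ and $L>1$, then $\inf_{\tilde\phi}\sup R(\tilde\phi,f)\gtrsim\epsilon_n^{2s}(\beta)$.
\item[(iii)] If $T(u)=u\log u$ and $L\ge L_0(\beta,d)$, then $\inf_{\tilde\phi}\sup R(\tilde\phi,f)\gtrsim n^{-1}+\eta_n^2(\beta)$.
\end{enumerate}
\end{theorem}

For $T=T_s$ and $L>1$ it follows that
\[
\inf_{\tilde\phi}\sup_{f\in H(\beta,L)}R(\tilde\phi,f)\asymp n^{-1}+r_n^2(\beta,1)+\epsilon_n^{2s}(\beta).
\]
Indeed, for $s\le1$ the last term dominates, and for $s>1$ we can apply (i) with $t=1$ and $u_0$ slightly above $1$. The same relation holds for every non-affine $T\in C^s$ with $s\ge4$, once $L$ is large enough. Thus the threshold \eqref{eq:sstar} is exact. The case $s=1$ shows that the minimax rate for the $L_1$ distance to the uniform density is $\epsilon_n(\beta)$. This is smaller than $(n\log n)^{-\beta/(2\beta+d)}$ by the factor $(\log n)^{-d/(2\beta+d)}$.

Part (i) also gives the price of adaptation. Let $\beta<d/4$, and suppose that $R(\tilde\phi,f_0)\le n^{-\gamma}r_n^2(\beta,1)$ for some $\gamma\in(0,1]$. When $s\ge s^*(\beta)$, this holds for any estimator that is rate optimal, up to logarithmic factors, over a smoother ball containing $f_0$. Taking $t=(\gamma/2)\log n$ gives $\sup R(\tilde\phi,f)\gtrsim r_n^2(\beta,\log n)$. So the logarithm in \eqref{eq:main} is necessary.

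At $\beta=d/4$, suppose that $T''(1)\ne0$ and take $f_0\equiv1$. The efficient variance at $f_0$ is zero, so efficiency in mean square means $R(\tilde\phi,f_0)=o(1/n)$. Applying (i) for each fixed $t$ then gives $n\sup R(\tilde\phi,f)\to\infty$.

\section{Discussions}

The term $\epsilon_n^s$ is sharp over the class $C^s$, but a particular integrand may allow a faster rate. The entropy is an example: its only singularity is at zero, where the noise is small. We have not determined the rate for every individual $T$. In particular, we do not settle $\int f^\gamma d\mu$ for all noninteger $\gamma$.

Lemma \ref{lem:U} has a Gaussian counterpart, and we expect $\epsilon_n(\beta)$ to be the rate for the $L_1$ norm in the white noise model as well. Only the density model is treated here. Finally, we have made no attempt to optimize constants or computational cost, and exact asymptotic constants outside the efficient range remain open.

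\appendix
\section{Proof of Theorems}

\subsection*{Proof of Theorem \ref{thm:lepski}}

Fix $f\in H(\beta,L)$ and an integer $M\in[\|f\|_\infty,L+3]$. Let $b_*$ be the largest grid point not exceeding $\beta-A_0/\log n$. For large $n$ the grid contains all multiples of $1/\log n$ in any fixed compact subset of $(0,\infty)$. Hence $\beta-b_*\le(A_0+1)/\log n$. By Lemma \ref{lem:class}, \eqref{eq:cand} applies at every grid point $b\le b_*$.

If $\theta_n\in I_b$ for all $b\le b_*$, then $\hat\phi_M$ and $\theta_n$ both lie in $I_{b_*}$. Otherwise let $b\le b_*$ be the first grid point with $\theta_n\notin I_b$, and let $b^-$ be its predecessor. Then $\hat\phi_M$ and $\theta_n$ both lie in $[-n^{1/4},n^{1/4}]$, and also in $I_{b^-}$ if $b^-$ exists. Setting $\varrho_{b^-}=\infty$ when it does not, we obtain for any choice of levels
\begin{equation}\label{eq:oracle}
\E_f(\hat\phi_M-\theta_n)^2\le4\varrho_{b_*}^2+20\sum_{b\le b_*}e^{-t_b}\min(\varrho_{b^-}^2,n^{1/2}).
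\end{equation}
There are at most $\log^2n$ grid points, so those with $t_b=3\log n$ contribute $O(n^{-2})$.

By Bernstein's inequality and the H\"older condition, $\|\hat f-f\|_\infty\le1$ with probability at least $1-n^{-3}$. On this event $\hat M\in[\|f\|_\infty,L+3]$. Therefore $\E_f(\hat\phi_{\hat M}-\theta_n)^2$ is at most $4n^{-5/2}$ plus the sum of the bounds \eqref{eq:oracle} over the boundedly many integers $M$ in this interval. Averaging over the Poisson numbers does not increase the risk, by Jensen's inequality. \qed

\subsection*{Proof of Theorem \ref{thm:poly}}

Expand $Q(\sigma y)$ in the Chebyshev polynomials of $[0,1]$. The coefficients of this expansion are at most $2B$ in absolute value. The monomial coefficients of the $k$th such polynomial alternate in sign, so their absolute sum is its absolute value at $y=-1$, which is at most $6^k$. Hence $\sum_l|a_l|\le3\cdot6^mB$.

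Put $\Delta_j=\int u_jh\,d\mu$ and $\kappa=1+2^{b/2}$. By \eqref{eq:P},
\[
h(x)=\sum_{j\ge0}\Delta_j,\qquad|\Delta_j|\le\kappa\sigma2^{-jb/2},\qquad
\Big(\frac1\nu\int u_j^2f\,d\mu\Big)^{1/2}\le\frac{\kappa\sigma2^{j(b+d)/2}}{\sqrt{\log n}} .
\]
Write $|\mathbf j|=j_1+\dots+j_l$. By Lemma \ref{lem:U}, $\E U(u_{j_1}\otimes\dots\otimes u_{j_l})=\prod_i\Delta_{j_i}$. For $l\le m$,
\[
\sigma^{-l}\sum_{|\mathbf j|>A_1m}\prod_i|\Delta_{j_i}|\le\kappa^l\,2^{-bA_1m/4}\sum_{\mathbf j}2^{-b|\mathbf j|/4}\le\Big(\frac{\kappa\,2^{-bA_1/4}}{1-2^{-b/4}}\Big)^m .
\]
Choose $A_1$ so that the last expression is at most $(18e)^{-m}$. This proves the bias bound.

For $S\subset\{1,\dots,l\}$ we have $|S|!\le(\log n)^{|S|}$. Lemma \ref{lem:U} therefore gives
\[
\|U(u_{j_1}\otimes\dots\otimes u_{j_l})\|_2\le\sum_S\ \prod_{i\in S}\kappa\sigma2^{j_i(b+d)/2}\prod_{i\notin S}\kappa\sigma\le(2\kappa\sigma)^l\,2^{|\mathbf j|(b+d)/2}.
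\]
The number of $\mathbf j$ with $|\mathbf j|\le A_1m$ is $\binom{A_1m+l}{l}\le2^{(A_1+1)m}$. By Minkowski's inequality,
\[
\|\hat Q\|_2\le3B\big(12\kappa\,2^{A_1+1+A_1(b+d)/2}\big)^m\le Be^{A_2m}
\]
for a suitable $A_2$. \qed

\subsection*{Proof of Theorem \ref{thm:main}}

We first show that the $\hat\phi_{b,t}$ are candidates for $\theta_n=\phi(f)+\Gamma_n[T'(f)]$ with rate $\rho=r_n(b,t)+\epsilon_n^s(b)$. As noted, we may assume $s\le4$. Let $f\in\cF_n(b,M)$. The definitions give $2^J\ge n^{1/(3b+2d)}$ and
\begin{equation}\label{eq:scales}
\delta^2\asymp\frac{K\log n}{n},\qquad\frac\delta m\asymp\epsilon_n(b),\qquad k_2^{-2b/d}\asymp\frac{\sqrt{tk_2}}n\asymp r_n(b,t).
\end{equation}
Since $\frac d{2b+d}<\frac{2d}{4b+d}<1+\frac d{2b+d}$, we also have
\begin{equation}\label{eq:k}
K\log^2n\le k_2\le nK,\qquad K\le k_3\le k_2,\qquad k_3^2\lesssim nk_2,\qquad Kk_3^2\ge k_2^2 .
\end{equation}

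\paragraph{Control of the pilot.}
The definition of $\cF_n(b,M)$ gives $\|f-\Pi_{J+j}f\|_\infty\lesssim\delta2^{-jb}$. Apply Bernstein's inequality to the $O(K)$ empirical coefficients of $g$ in local orthonormal bases, whose elements are bounded by $C\sqrt K$. With probability at least $1-n^{-4}$,
\[
\|g-\Pi_Jf\|_\infty\lesssim\sqrt{K\log n/n}+K\log n/n\lesssim\delta .
\]
We condition on a first half for which this holds. Then $\|h\|_\infty\lesssim\delta$. Moreover $P_jh-h=\Pi_{J+j}f-f$, and
\[
\frac1\nu\int P_j(x,y)^2f(y)dy\lesssim\frac{K2^{jd}}n\lesssim\frac{\delta^22^{jd}}{\log n}.
\]
Thus \eqref{eq:P} holds at every $x$ if $C_1$ is large enough.

\paragraph{Control of the Taylor remainder.}
On $[-\sigma,\sigma]$ we have $|R_x|\lesssim\delta^s$, and $|R_x-Q_x|\lesssim(\delta/m)^s$ by Lemma \ref{lem:approx}(a). Hence Theorem \ref{thm:poly} applies with $B\asymp\delta^s$. Using \eqref{eq:m},
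\begin{equation}\label{eq:rem}
|\E\hat Q_x-R_x(h(x))|\lesssim(\delta/m)^s,\qquad\sum_D\Big\|\int_D\hat Q_x\,dx\Big\|_2^2\lesssim\delta^{2s}K^{-1/2}.
\end{equation}

\paragraph{Control of the quadratic and cubic terms.}
Let $2\le l<s$ and $\bar h=\Pi^{(l)}h$. Then $\E U(u^{D,l})=\int\alpha\{lh\bar h^{l-1}-(l-1)\bar h^l\}d\mu$. The difference between $h^l$ and the expression in braces is $(h-\bar h)^2$ for $l=2$, and $(h-\bar h)^2(h+2\bar h)$ for $l=3$. Since $h-\bar h=f-\Pi^{(l)}f$, the total bias in estimating $\int T^{(l)}(g)h^l/l!\,d\mu$ is at most a constant times
\[
\delta^{l-2}k_l^{-2b/d}\le k_2^{-2b/d}\asymp r_n(b,t).
\]
For $l=3$ this uses $\delta=K^{-b/d}$ and $Kk_3^2\ge k_2^2$.

The kernel $u=u^{D,l}$ is bounded by $Ck_l^{l-1}$. It vanishes unless all its arguments lie in one of the $k_l/K$ dyadic subcubes of $D$ of volume $1/k_l$. For $|S|=i\ge1$ it follows that $|u_S|\lesssim\delta^{l-i}k_l^{i-1}$, and that $u_S$ vanishes outside a set of measure $k_l^{1-i}/K$. Also $|u_\emptyset|\lesssim\delta^l/K$. By Lemma \ref{lem:U},
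\[
\sum_D\|U(u^{D,l})\|_2^2\lesssim\frac{\delta^{2l}}K+\sum_{i=1}^l\frac{\delta^{2(l-i)}k_l^{i-1}}{n^i}\lesssim\frac{k_2}{n^2}.
\]
Here the first term and the term $i=1$ are $O(K\log^2n/n^2)$ by \eqref{eq:scales}, and the remaining comparisons are in \eqref{eq:k}.

Together with \eqref{eq:rem}, this gives $\sum_D\E Z_D^2\le V$ for large $C_2$. Each $Z_D$ depends only on $\cN_2\cap D$, so the $Z_D$ are independent and Lemma \ref{lem:clip} applies. Since $K$ is at least a positive power of $n$, \eqref{eq:scales} gives $\sqrt{Vt}\lesssim\rho$.

\paragraph{Control of the linear term.}
Let $s>1$. The term in braces in $\tilde\phi_{12}$ equals
\[
\int T'(g)h\,d\mu+\Gamma^{(2)}[T'(f)]+\Gamma^{(2)}[T'(g)-T'(f)].
\]
We have $\|T'(g)-T'(f)\|_\infty\lesssim\delta^{\min(s,2)-1}$. By Hoeffding's inequality, with probability at least $1-n^{-4}$ the last term is $O(\delta^{\min(s,2)}K^{-1/2})$. For $s\le2$ this is $O((\delta/m)^s)$. For $s>2$ it is $O(\sqrt K\log n/n)=O(\sqrt{k_2}/n)$. In both cases it is $O(\rho)$.

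\paragraph{Combining the bounds.}
Outside the exceptional events above,
\[
\big|\tilde\phi_{12}-\phi(f)-\Gamma^{(2)}[T'(f)]\big|\le C\rho+|W|,
\]
where $W$ is the sum in Lemma \ref{lem:clip}. Cross-fitting combines the two linear terms into $\Gamma_n[T'(f)]$. The exceptional events for both halves have total probability at most $n^{-3}\le e^{-t}$. Lemma \ref{lem:clip} now gives both parts of \eqref{eq:cand}, because $n\cdot n^{-3}\le\rho^2$.

\paragraph{Proof of (i) and (iii).}
Changing $b$ by $O(1/\log n)$ changes $r_n(b,t)$ and $\epsilon_n(b)$ by bounded factors. Also $\theta_n$ is bounded over $H(\beta,L)$, and $\E_f\Gamma_n[T'(f)]^2\lesssim1/n$. So (i) follows from Theorem \ref{thm:lepski}. For (iii), take $M=\lceil L\rceil$, $b=\beta-A_0/\log n$ and $t=1$. Project $\hat\phi_{b,1}$ onto $[-n^{1/4},n^{1/4}]$ and use the second part of \eqref{eq:cand}.

\paragraph{Proof of (ii).}
We use \eqref{eq:oracle}. A grid point with $t_b<3\log n$ lies in $[d/16,7d/16]$. For such points $b^-=b-1/\log n$, and the constants $C_*$ are bounded. Both $8b/(4b+d)$ and $6b/(2b+d)$ are at least $1-(4/d)|b-d/4|$. Since $s\ge3$, it follows that
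\[
\varrho_{b^-}^2\lesssim t_b\,n^{-1+(4/d)|b-d/4|}\le t_be^{t_b/4}/n .
\]
These points therefore contribute at most $Cn^{-1}\sum_be^{-t_b/2}\lesssim e^{-\ell_n/2}/n$, as the terms decay geometrically on each side of $d/4$. If $\beta=d/4$, then $t_{b_*}\le\ell_n+O(1)$, so $r_n^2(b_*,t_{b_*})\lesssim\sqrt{\ell_n}/n$. The passage from $M$ to $\hat M$ is unchanged. \qed

\subsection*{Proof of Theorem \ref{thm:entropy}}

Put $f_n=f+1/n$. We show that the $\hat\phi_{b,t}$ are candidates for $\theta_n=\phi(f)+\Gamma_n[\log f_n]$ with rate $\eta_n(b)$. Let $f\in\cF_n(b,M)$. Now $2^J\ge n^{1/(3b+2d)}$ and
\[
K\log n/n\le\delta\lesssim K\log n/n,\qquad\delta/m^2\asymp\eta_n(b).
\]

\paragraph{Control of the pilot.}
We use a standard likelihood ratio argument \citep[compare][]{WS}. We have $|\mathcal P_D|\le n^C$. Adding $3\delta$ to a polynomial that approximates $f$ on $D$, and rounding its coefficients, gives $p^*\in\mathcal P_D$ with $f+\delta\le p^*\le f+5\delta$. For $p\in\mathcal P_D$, the Laplace functional of the Poisson process gives
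\begin{align*}
\E\,e^{(\mathcal L(p)-\mathcal L(p^*))/2}
&=\exp\Big(\nu\int_D\big\{f\sqrt{p/p^*}-f-\tfrac12(p-p^*)\big\}d\mu\Big)\\
&\le\exp\Big(\nu\int_D\big\{5\delta-\tfrac12(\sqrt p-\sqrt{p^*})^2\big\}d\mu\Big).
\end{align*}
The inequality uses $f\le p^*$ in the first term and $f\ge p^*-5\delta$ in the second. Since $\nu\delta/K\ge(\log n)/4$, we can apply Markov's inequality and a union bound over $p$ and $D$. For large $C_0$, with probability at least $1-n^{-4}$ we obtain $p^*\in\mathcal C_D$ for every $D$. We condition on a first half for which this holds.

By Cramer's rule and the maximality of the determinant, $p^*-g$ is a linear combination of the $p_i-g$ with coefficients in $[-1,1]$. Also $|p_i-g|\le\sqrt{\tau_0}(2\sqrt g+\sqrt{\tau_0})\le3\sqrt{w\tau_0}$. Hence
\begin{equation}\label{eq:env}
|h|\lesssim\sqrt{w\tau_0},\qquad f\lesssim w,\qquad\delta\le w\lesssim1,\qquad\int_D\tau_0\,d\mu\lesssim\delta/K .
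\end{equation}

\paragraph{Control of the weighted projections.}
Orthonormality gives $\int_{D'}\Lambda_jd\mu=d_b\,\mu(D')$ for $D'\in\cD_{J+j}$. Moreover
\[
\sum_iq_i(x)^2=\sup\Big\{q(x)^2:\int_{D'}q^2/w\,d\mu\le1\Big\}\lesssim\frac1{\mu(D')},
\]
where $q$ ranges over polynomials. Thus $\Lambda_j\lesssim1/\delta$, and
\begin{equation}\label{eq:tau}
\tau\lesssim1,\qquad\int_D\tau\,d\mu\lesssim\delta/K,\qquad\delta\Lambda_j\le2^{jb}\tau .
\end{equation}
For $x\in D'$ we have $\int P_j(x,y)^2w(y)dy=w(x)\Lambda_j(x)/\mu(D')$. With \eqref{eq:env} and \eqref{eq:tau}, this yields
\[
\frac1\nu\int P_j(x,y)^2f(y)dy\lesssim\frac{K2^{jd}}nw(x)\Lambda_j(x)\le\frac{w(x)\tau(x)2^{j(b+d)}}{\log n}.
\]

Next let $p$ be a polynomial with $|f-p|\le\delta2^{-jb}$ on $D'$. Since $P_j$ reproduces polynomials, $P_jh-h=P_j(f-p)-(f-p)$ on $D'$. By the Cauchy--Schwarz inequality and $w\ge\delta$,
\[
|P_j(f-p)(x)|^2\le\frac{w(x)\Lambda_j(x)}{\mu(D')}\int_{D'}\frac{(f-p)^2}w\,d\mu\le w(x)\Lambda_j(x)\,\delta2^{-2jb}\le w(x)\tau(x)2^{-jb}.
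\]
Also $|f-p|\le\sqrt{w\tau}\,2^{-jb}$. So \eqref{eq:P} holds at every $x$ with $\sigma=\sigma(x)$, if $C_1$ is large enough. As $f\ge0$, we have $h(x)\in I(x)$.

\paragraph{Control of the remainder.}
We claim that
\begin{equation}\label{eq:Rx}
\sup_{I(x)}|R_x|\lesssim\tau(x)\log n,\qquad\cE_m(R_x;I(x))\lesssim\tau(x)/m^2 .
\end{equation}
We suppress $x$ and consider two cases.

Suppose $g\le2\sigma$. Then $\sigma^2\le C_1^2(2\sigma+\tau)\tau$, so $\sigma\lesssim\tau$. For $v\in I(x)$ we have $g+v\in[0,3\sigma]$, and the first bound follows from $\sigma/g\lesssim1/\delta\le n$. With $y=(g+v)/(3\sigma)$, the function $R_x$ is $3\sigma y\log y$ plus an affine function. The second bound follows from Lemma \ref{lem:approx}(b).

Suppose $g>2\sigma$. Since $\sigma^2\ge g\tau$, we have $\tau\le g/4$. Hence $w\le2g$ and $\sigma^2/g\lesssim\tau$. For $|v|\le\sigma$,
\[
R_x(v)=\sum_{l\ge2}\frac{(-v)^l}{l(l-1)g^{l-1}} .
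\]
This series is $O(\sigma^2/g)$, and its tail beyond degree $m$ is $O(2^{-m}\sigma^2/g)$. This proves \eqref{eq:Rx}.

Since $I(x)\supset[0,\sigma(x)]$, Theorem \ref{thm:poly} applies with $B\asymp\tau(x)\log n$. Integrating over $x$, and using \eqref{eq:m} and \eqref{eq:tau}, we get
\[
\Big|\sum_D\E Z_D-\int R_x(h(x))dx\Big|\lesssim\frac\delta{m^2},\qquad\|Z_D\|_2\lesssim K^{1/4}\frac{\delta\log n}K .
\]
So $\sum_D\E Z_D^2\le V$ for large $C_2$. The $Z_D$ are independent, and $\sqrt{Vt}\lesssim\delta/m^2$.

\paragraph{Control of the linear term.}
Since $f\log f=f\log g+h+R_x(h)$ and $\int h\,d\mu=1-\int g\,d\mu$,
\[
\tilde\phi_{12}-\phi(f)-\Gamma^{(2)}[\log f_n]=\Gamma^{(2)}[\log(g/f_n)]+\sum_D\bar Z_D-\int R_x(h(x))dx .
\]
Both $g$ and $f_n$ take values in $[1/n,M+5]$, so $|\log(g/f_n)|\lesssim\log n$. Considering $g\ge f_n/4$ and $g<f_n/4$ separately gives $\sqrt{f_n}\,|\log(g/f_n)|\lesssim|\sqrt g-\sqrt{f_n}|\log n$. On each $D$ we have $p^*\in\mathcal C_D$ and $(\sqrt{p^*}-\sqrt{f_n})^2\le5\delta$. Therefore $\int f\log^2(g/f_n)d\mu\lesssim\delta\log^2n$. By Bernstein's inequality, with probability at least $1-n^{-4}$,
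\[
|\Gamma^{(2)}[\log(g/f_n)]|\lesssim\sqrt{\frac{\delta\log^3n}n}+\frac{\log^2n}n\lesssim\frac{\delta\log n}{\sqrt K}\lesssim\frac\delta{m^2}.
\]

\paragraph{Combining the bounds.}
Lemma \ref{lem:clip} and cross-fitting give \eqref{eq:cand}, exactly as in the previous proof. Since $|\theta_n|\lesssim\log n$, Theorem \ref{thm:lepski} gives $\E_f(\hat\phi-\theta_n)^2\lesssim\eta_n^2(\beta)$. The inequality $\log^2(1+y)\le y$ yields
\[
\E_f\Gamma_n[\log f_n-\log f]^2\le n^{-1}\int f\log^2\big(1+1/(nf)\big)d\mu\le n^{-2}.
\]
Finally, $\int f\log^2f\,d\mu$ is bounded over $H(\beta,L)$, so $\E_f\Gamma_n[\log f]^2\lesssim1/n$. \qed

\subsection*{Proof of Theorem \ref{thm:lower}}

Fix a nonzero infinitely differentiable function $\psi$ with compact support in $(0,1)^d$ and $\int\psi\,d\mu=0$. Divide a cube $\Omega_0$ into $K$ congruent subcubes. Let $\psi_i$ be $\delta=c_1K^{-\beta/d}$ times the copy of $\psi$ rescaled to the $i$th subcube. Then $\|\sum_i\xi_i\psi_i\|_{C^\beta}\le Cc_1$ whenever $|\xi_i|\le2$. For a small constant $c_1$, all the densities below therefore belong to $H(\beta,L)$.

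\paragraph{Proof of (i).}
Let $\Omega_0$ be the cube on which $f_0=u_0$, and take $K\asymp(n^2/t)^{d/(4\beta+d)}$. Put $f_\xi=f_0+\sum_i\xi_i\psi_i$ for $\xi\in\{-1,1\}^K$. By Taylor's theorem, uniformly in $\xi$,
\[
\phi(f_\xi)-\phi(f_0)=\big(\tfrac12T''(u_0)+o(1)\big)\mu(\Omega_0)\,\delta^2\int\psi^2d\mu .
\]
So $|\phi(f_\xi)-\phi(f_0)|\ge2z$ for some $z\asymp r_n(\beta,t)$.

Let $\bar{\mathbb P}$ be the uniform mixture of the laws of the sample under the $f_\xi$, and let $\lambda=n\int\psi_1^2d\mu/u_0$. With $\xi,\xi'$ independent and uniform,
\[
\E_{f_0}\Big(\frac{d\bar{\mathbb P}}{d\mathbb P_{f_0}}\Big)^2=\E\Big(1+\frac\lambda n\sum_i\xi_i\xi_i'\Big)^n\le(\cosh\lambda)^K\le e^{K\lambda^2/2}\le e^t ,
\]
because $K\lambda^2\le Cc_1^4t$ and $c_1$ is small. Let $G=\{|\tilde\phi-\phi(f_0)|\ge z\}$. If $e^tR(\tilde\phi,f_0)\le z^2/4$, then $\mathbb P_{f_0}(G)\le e^{-t}/4$. The Cauchy--Schwarz inequality then gives $\bar{\mathbb P}(G)\le1/2$, so $\max_\xi R(\tilde\phi,f_\xi)\ge z^2/2$. This proves the first inequality.

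For the second, let $\psi_0$ be $\psi$ rescaled to $\Omega_0$. The map $\zeta\mapsto\phi(f_0+\zeta\psi_0)$ has nonzero second derivative at $0$. Hence it has nonzero first derivative at some arbitrarily small $\zeta_0$. The densities with $\zeta=\zeta_0$ and $\zeta=\zeta_0+n^{-1/2}$ have $\chi^2$ divergence $O(1/n)$, and their functionals differ by at least $cn^{-1/2}$. Le Cam's two-point bound gives the claim.

\paragraph{Proof of (ii).}
Apply Lemma \ref{lem:match} with $f_*\equiv1$, $\Omega_0=\Omega$ and $K\asymp(n/\log n)^{d/(2\beta+d)}$. Then $n\int\psi_i^2d\mu\lesssim\log n$. For $s\ne2$ we have $F(v)=\delta^s|v|^s\int|\psi|^sd\mu$. For $s=2$, choose $\psi$ with $\int\psi_+^2d\mu\ne\int\psi_-^2d\mu$. Then $F$ is a multiple of $v^2$ plus $c\,\delta^2v|v|$, with $c\ne0$. In both cases Lemma \ref{lem:approx}(b) gives $\cE_m(F)\gtrsim(\delta/m)^s\asymp\epsilon_n^s(\beta)$. The oscillation of $F$ is $O(\delta^s)$, so Lemma \ref{lem:match} applies.

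\paragraph{Proof of (iii).}
Let $f_0$ be an infinitely differentiable density that vanishes on a cube $\Omega_0$ and equals some $u_0>0$ on a congruent cube $\Omega_1$. Take $L_0>\|f_0\|_{C^\beta}$. The term $n^{-1}$ follows from (i).

Take $K\asymp(n/\log n)^{d/(\beta+d)}$ and a nonzero infinitely differentiable $\varphi\ge0$ with compact support in $(0,1)^d$. Redefine $\psi_i$ as the copy of $\delta\varphi$ on the $i$th subcube of $\Omega_0$, minus its copy on the $i$th subcube of $\Omega_1$. Let $f_*=f_0+\sum_i\psi_i$. Then $|\psi_i|\le f_*$ and $n\int\psi_i^2/f_*\,d\mu\lesssim n\delta/K\lesssim\log n$. In Lemma \ref{lem:match},
\[
F(v)=\mu(\Omega_0)\int\big\{T(\delta(1+v)\varphi)+T(u_0-\delta(1+v)\varphi)\big\}d\mu .
\]
This is $c\,\delta(1+v)\log(1+v)$ with $c>0$, plus an affine function, plus $O(\delta^2)$. By Lemma \ref{lem:approx}(b), $\cE_m(F)\gtrsim\delta/m^2\asymp\eta_n(\beta)$. The oscillation of $F$ is $O(\delta\log n)$, and Lemma \ref{lem:match} completes the proof. \qed

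\section{Proof of Lemmas}

\subsection*{Proof of Lemma \ref{lem:class}}

On a cube of $\cD_j$, take a Taylor polynomial of $f$ of degree $\min(\lceil b\rceil,\lceil\beta\rceil-1)$. Its error is at most $C(\beta,d)L2^{-j\min(\beta,b+1)}$. If $2^j\ge n^{1/(3b+2d)}$ and $b\le\beta-A_0/\log n$, the ratio of this bound to $2^{-jb}$ is at most
\[
C(\beta,d)L\exp\{-\min(A_0,\log n)/(3\beta+2d)\}.
\]
This is at most $1$ for large $A_0$ and $n$. \qed

\subsection*{Proof of Lemma \ref{lem:U}}

If $g$ is replaced by $f$, then $\nu^lU(u)$ is the multiple Wiener--It\^o integral $\mathcal I_l(u)$ of $\cN_2$. For $l\ge1$ this integral has mean zero and second moment $l!\,\nu^l\int\tilde u^2f^{\otimes l}$, where $\tilde u$ is the symmetrization of $u$ \citep[Chapter 12]{LP}. Symmetrization does not increase the $L_2(f^{\otimes l})$ norm. For general $g$, substitute $-g=-f+h$ in each integrated coordinate of $U(u)$ and collect terms. This gives
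\[
U(u)=\sum_S\nu^{-|S|}\mathcal I_{|S|}(u_S),
\]
where the term $S=\emptyset$ is the constant $\int u\,h^{\otimes l}$. Take expectations for the first claim, and use Minkowski's inequality for the second. \qed

\subsection*{Proof of Lemma \ref{lem:clip}}

Since $|Z_i-\bar Z_i|\le Z_i^2\sqrt{t/V}$, we have $|\E W|\le\sqrt{Vt}$. Also $\mathrm{Var}(W)\le V$, which gives the second claim. The variables $\bar Z_i-\E\bar Z_i$ are bounded by $2\sqrt{V/t}$. By Bernstein's inequality, $|W-\E W|\le\sqrt{2Vt}+\frac23\sqrt{Vt}$ with probability at least $1-2e^{-t}$. This gives the first claim. \qed

\section{Technical Lemmas}

The first lemma collects classical facts. For (a) see \citet[Chapter 7]{DL}. For (b) see \citet{Be}, \citet{Ti} and \citet{WY}. For (c) see \citet{LNS} and \citet{CL}.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item[(a)] For $m\ge s$ we have $\cE_m(F;[-\sigma,\sigma])\le C(s)(\sigma/m)^s\|F\|_{C^s}$. If $F$ is continuously differentiable, then $\cE_{m+1}(F)\le Cm^{-1}\cE_m(F')$.
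\item[(b)] If $s>0$ is not an even integer, then $\cE_m(|v|^s)\asymp m^{-s}$. Also $\cE_m(v\log v;[0,1])\asymp m^{-2}$. The case $s=3$ and the second part of (a) imply $\cE_m(v|v|)\gtrsim m^{-2}$.
\item[(c)] For continuous $F$ there are probability measures $\pi_0,\pi_1$ on $[-1,1]$ with equal moments up to order $m$ and $\int F\,d\pi_1-\int F\,d\pi_0=2\cE_m(F)$.
\end{enumerate}
\end{lemma}

In the first bound of (a), only the H\"older seminorm of the highest derivative of $F$ is needed.

\begin{lemma}\label{lem:match}
Let $f_*$ be a density. Let $\psi_1,\dots,\psi_K$, with $K\le n$, have disjoint supports and satisfy $\int\psi_id\mu=0$, $|\psi_i|\le f_*$ and $n\int\psi_i^2/f_*\,d\mu\le C_3\log n$. Put $f_\xi=f_*+\sum_i\xi_i\psi_i$ for $\xi\in[-1,1]^K$, and suppose that
\[
\phi(f_\xi)=\mathrm{const}+K^{-1}\sum_iF(\xi_i)
\]
with $F$ continuous. Let $m=\lceil(2eC_3+4)\log n\rceil$. If the oscillation of $F$ on $[-1,1]$ is $o(\sqrt K\,\cE_m(F))$, then every estimator satisfies $\sup_\xi R(\tilde\phi,f_\xi)\ge\cE_m^2(F)/5$.
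\end{lemma}

\begin{proof}
Draw the $\xi_i$ independently from $\pi_0$, or independently from $\pi_1$, with $\pi_0,\pi_1$ as in Lemma \ref{lem:approx}(c). First suppose that we observe a Poisson process of intensity $2nf_\xi$. Its restrictions to the supports of the $\psi_i$ are independent under both priors. On the $i$th support, the likelihood ratio with respect to $f_*$ at $\xi_i=v$ is $\mathcal R_v=\prod_Y\{1+v\psi_i(Y)/f_*(Y)\}$. It satisfies
\[
\E_{f_*}\mathcal R_v\mathcal R_{v'}=e^{\lambda vv'},\qquad\lambda=2n\int\psi_i^2/f_*\,d\mu\le2C_3\log n .
\]
Since the moments agree up to order $m$,
\[
\E_{f_*}\Big(\int\mathcal R_v\,d(\pi_1-\pi_0)(v)\Big)^2=\sum_{k>m}\frac{\lambda^k}{k!}\Big(\int v^kd(\pi_1-\pi_0)\Big)^2\le4e^{e\lambda-m}\le4n^{-4}.
\]
The total variation distance between the two mixtures is therefore at most $Kn^{-2}\le1/n$. Except with exponentially small probability, the process contains an i.i.d.\ sample of size $n$. So the distance between the two mixtures of sample laws also tends to zero.

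Under the two priors, the means of $\phi(f_\xi)$ differ by $2\cE_m(F)$ and the variances are $o(\cE_m^2(F))$. Consider the test that compares $\tilde\phi$ with the midpoint of the means. By Markov's inequality, its two error probabilities sum to at most
\[
4\sup_\xi R(\tilde\phi,f_\xi)/\cE_m^2(F)+o(1).
\]
This sum is at least $1-o(1)$, which proves the lemma.
\end{proof}

\end{document}
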